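# Tight Bulow–Klemperer Theorems for Asymmetric Bidders, and the Power of an Anonymous Reserve

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hartline and Roughgarden (2009) asked how much of the optimal revenue simple auctions obtain from independent, regular, non-identical bidders. We settle their question on duplicated bidders. The second-price auction with duplicates earns at least 3/4 of the optimal revenue, and VCG with duplicates earns at least 2/3 of it in every matroid environment. Both constants are tight, and we find the tight constants for every number of copies. The previous guarantee was 1/2 in both settings. We also show that the second-price auction with an anonymous reserve is a 2.277-approximation. Its worst-case ratio was known to lie in [2.15, 2.62].

## 1. Introduction

There are $n$ bidders with independent regular values, not necessarily identically distributed. Let OPT be the optimal revenue [9]. The optimal auction discriminates between bidders and depends on every distribution. There are two standard simple alternatives.

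**More competition.** For identical bidders, the second-price auction with one extra bidder earns at least OPT [2]. For non-identical bidders, Hartline and Roughgarden [6] duplicate every bidder.

Let $\mathrm{SPA}_k$ be the revenue of the second-price auction, without a reserve, on $k$ independent copies of each bidder. When the feasible sets of winners form a matroid, let $\mathrm{VCG}_k$ be the corresponding VCG revenue. As in [6], at most one copy of each bidder may win. OPT always refers to the original bidders.

Hartline and Roughgarden proved $\mathrm{VCG}_2\ge\frac12\mathrm{OPT}$, and gave a single-item example with ratio 3/4. Fu, Liaw and Randhawa [5] record the tight ratio as an open question and prove that it is 3/4 for one item and $n=2$. They also show that one well-chosen duplicate yields $0.108\cdot\mathrm{OPT}$, even against the ex ante relaxation.

**An anonymous reserve.** Let AR be the revenue of the second-price auction with the best common reserve. The worst-case value of OPT/AR was placed in $[2,4]$ by [6]. Alaei et al. [1] lowered the upper bound to about 2.718 and asked for the tight ratio.

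The best previous bounds are 2.15 from below [8] and about 2.62 from above [7]; see also the summary in [4]. The upper bounds in [1, 7] analyze an anonymous *posted price*. For posted prices 2.62 is tight [8], so that approach cannot go further.

### New results

For $k\ge2$ let
$$c_k=(k-1)\Big(1-\big(1-\tfrac1k\big)^{k/(k-1)}\Big).$$
Thus $c_2=3/4$, $c_3\approx0.911$, $c_4\approx0.956$, and $1-c_k\sim1/(2k^2)$.

**Theorem 1.** For one item and any number of independent regular bidders, $\mathrm{SPA}_k\ge c_k\,\mathrm{OPT}$. The constant is best possible for every $k\ge2$.

**Theorem 2.** In every matroid environment with independent regular bidders, $\mathrm{VCG}_k\ge\frac{k}{k+1}\mathrm{OPT}$. The constant is best possible for every $k\ge2$, already for multi-unit auctions.

So the number of copies needed to guarantee $(1-\varepsilon)\mathrm{OPT}$ is asymptotically $1/\sqrt{2\varepsilon}$ for one item and $1/\varepsilon$ for matroids.

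**Theorem 3.** For one item and independent regular bidders, $\mathrm{OPT}\le2.277\cdot\mathrm{AR}$.

Thus an anonymous reserve has a strictly better worst-case guarantee than an anonymous price. Its ratio is now known to within 6%. We do not determine that ratio exactly.

**Theorem 4.** In the same setting, duplicate only the bidder with the largest monopoly revenue. The second-price auction then earns at least $\mathrm{OPT}/3$.

**Method.** Alaei et al. replace each revenue curve by one inscribed triangle, chosen by the ex ante relaxation. We instead inscribe a triangle for every virtual-value threshold $t$. This gives differential inequalities in $t$ that relate Myerson's revenue directly to the two highest values.

## 2. Preliminaries

Bidder $i$ has value $X_i=v_i(\xi_i)\ge0$, where $\xi_i$ is uniform on $(0,1)$ and $v_i$ is nonincreasing. Regularity means that the revenue curve $R_i(q)=qv_i(q)$ is concave. The monopoly revenue is $\sup R_i$, and the virtual value is $\varphi_i=R_i'(\xi_i)\le X_i$.

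For bounded values, Myerson's theorem [9, 3] states that
$$\mathrm{OPT}=\mathbb E\max_{I\text{ feasible}}\sum_{i\in I}\varphi_i .$$

It suffices to prove the guarantees for bounded values. Truncating values at $M$ replaces $R_i$ by the concave curve $\min(R_i(q),Mq)$. This does not increase the revenue of the simple auctions; for VCG, see (9) below. A monotone allocation rule in quantile space has revenue $\sum_i\int R_i\,d\mu_i$, with nonnegative measures $\mu_i$ that depend only on the rule. By monotone convergence, the truncated optimum tends to OPT.

We therefore assume bounded values, except in the examples. We extend $R_i$ continuously to $[0,1]$, so that $R_i(0)=0$.

For a threshold $t\ge0$ define
$$z_i=\Pr[\varphi_i>t],\qquad K_i=1-z_i,\qquad u_i=\mathbb E(\varphi_i-t)^+,\qquad r_i=u_i+tz_i=R_i(z_i),$$
$$K=\prod_iK_i,\qquad V=\sum_iu_i,\qquad J(t)=\mathbb E\max(t,\varphi_1,\dots,\varphi_n).$$
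The functions $u_i$ and $J$ are Lipschitz, with $u_i'=-z_i$ and $J'=K$ almost everywhere. Also $t\le J\le t+V$, and $u_i=0$ exactly when $z_i=0$. For one item, $J(0)=\mathrm{OPT}$.

The next lemma is the inscribed-triangle bound of [1], applied at quantile $z_i$.

**Lemma 5.** Fix $t>0$. If $z_i>0$, put $p_i=r_i/z_i>t$. Then
$$\Pr[X_i>x]\ge\frac{r_i}{r_i+xK_i}\qquad(0<x<p_i).$$
In all cases, $\Pr[X_i\le t]\le F_i:=tK_i/(t+u_i)$.

*Proof.* If $z_i=1$, then $X_i\ge p_i$. If $0<z_i<1$, let $q=r_i/(r_i+xK_i)\in[z_i,1]$. Concavity and $R_i(1)\ge0$ give $R_i(q)\ge r_i(1-q)/K_i=xq$. Hence $\Pr[X_i\ge x]\ge q$. Taking limits from the right gives the bound on $\Pr[X_i>x]$. The last statement is the case $x=t$, and is trivial if $z_i=0$. ∎

**Coins.** At threshold $t$, toss independent coins, where coin $i$ shows tails with probability $F_i$. Let $D$ be the probability of no heads, and $P$ the probability of at least two heads. By Lemma 5, the number of values above $t$ stochastically dominates the number of heads. Also
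$$D=\frac{K}{\prod_i(1+u_i/t)}\le\frac{tK}{t+V}.\tag{1}$$

For fixed $t$ and $u_1,\dots,u_n$, the formulas for $P$ and $K$ are affine in each $z_i$. An inequality between such functions holds on $[0,1]^n$ if it holds on $\{0,1\}^n$. At a vertex with two or more ones, $P=1$. At the vertex where only $z_i=1$,
$$P=1-\prod_{j\ne i}\frac t{t+u_j}\ge\frac{V-u_i}{t+V-u_i}.\tag{2}$$

## 3. One item: proof of Theorem 1

Fix $k\ge2$ and define, for $x\in[0,1]$,
$$f(x)=kx^{k-1}-(k-1)x^k,\qquad h(x)=(k-1)(1-x)+x^k,\qquad \omega(x)=\sum_{j=0}^{k-1}x^j.$$
Here $f(x)$ is the probability of at most one success in $k$ independent trials that each fail with probability $x$, so $f$ is increasing. The function $h$ is minimized at $a=(1-1/k)^{1/(k-1)}$. Direct calculation gives
$$h(a)=f(a)=c_k,\qquad\omega'(x)=\frac{1-f(x)}{(1-x)^2}.$$

### 3.1 Tightness

We use the example of [6] with a different parameter. Bidder 1 has $\Pr[X_1>x]=1/(1+x)$, so $R_1(q)=1-q$. Bidder 2 has the constant value $y=a/(1-a)$.

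Offering a very high price to bidder 1, and then $y$ to bidder 2, shows that $\mathrm{OPT}\ge1+y$. On the other hand,
$$\mathrm{SPA}_k=y+\int_y^\infty\Big(1-f\big(\tfrac x{1+x}\big)\Big)dx=y+k-\omega(a)=(1+y)h(a).$$
So $c_k$ cannot be improved.

### 3.2 An invariant

Let $N(x)$ be the probability that at most one of the $kn$ values exceeds $x$. Put
$$T(t)=\int_t^\infty(1-N(x))\,dx,\qquad B(t,J)=J\cdot h\big(\max(t/J,a)\big).$$

**Proposition 6.** For all $t>0$, we have $t+T(t)\ge B(t,J(t))$.

Since $T(0)=\mathrm{SPA}_k$, letting $t\to0$ proves Theorem 1.

To prove the proposition, define
$$\Lambda(\alpha,K)=k\alpha^{k-1}-(k-1)+(k-1)(1-\alpha^k)K.$$
Then $\Lambda(a,K)=c_kK$, and $\partial_\alpha\Lambda=k(k-1)\alpha^{k-2}(1-\alpha K)\ge0$. The function $B$ is continuously differentiable and nondecreasing in $J$. Almost everywhere,
$$\frac d{dt}B(t,J(t))=\Lambda\big(\max(t/J,a),K\big).$$

The key lemma says that wherever the differential form of the invariant fails, the invariant holds outright.

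**Lemma 7.** Take $t=1$ and $\alpha=1/(1+V)$. If
$$N(1)>\Lambda(\max(\alpha,a),K),\tag{3}$$
then $1+T(1)\ge(1+V)h(\alpha)$.

*Proof of Proposition 6 from Lemma 7.* Let $\Delta(t)=t+T(t)-B(t,J(t))$. This function is locally Lipschitz and vanishes for large $t$.

Suppose $\Delta(t)<0$, and rescale values so that $t=1$. Since $B(1,J)\le B(1,1+V)\le(1+V)h(\alpha)$, the conclusion of Lemma 7 fails. Hence
$$N(1)\le\Lambda(\max(\alpha,a),K)\le\Lambda(\max(1/J,a),K).$$
So $\Delta'\le0$ almost everywhere on the set $\{\Delta<0\}$. If $\Delta$ were ever negative, it could not return to zero as $t$ increases. ∎

### 3.3 Proof of Lemma 7

Assume (3). Write $\beta=1-\alpha=V/(1+V)$ and $z=1-K$, and let
$$\sigma(x,y)=\sum_{i,j\ge0,\ i+j\le k-2}x^iy^j.$$
We must show that
$$T(1)\ge\Gamma:=(1+V)h(\alpha)-1=V\sum_{j=1}^{k-1}(1-\alpha^j)=V\beta\,\sigma(1,\alpha).$$
Comparing the values with $k$ independent rounds of coins gives
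$$N(1)\le D^{k-1}\big(k(1-P)-(k-1)D\big)\le f(D)\le f(\alpha K).\tag{4}$$

**Step 1: the range of the parameters.** By (3) and (4), $f(\alpha K)>c_kK$. In particular $K>0$. For $k=2$, the bound $f(x)\le2x$ gives $V<5/3$.

For $k\ge3$ we claim that
$$(k-2)(V+z)\le\tfrac12,\qquad kD^{k-1}\ge(k-1)(k-2)(V+z).\tag{5}$$

First we bound $V$. The function $f(x)/x$ increases up to its maximum at $x_0=1-(k-1)^{-2}$. Moreover $x_0\le a$, because $x_0^{k-1}\le e^{-1/(k-1)}\le1-1/k$. If $\alpha\le x_0$, then $f(\alpha K)\le Kf(\alpha)\le c_kK$, a contradiction. Hence
$$V<\frac1{k(k-2)}.$$
For $k=3$ we have $f(x)/x\le9/8$ and $c_3>9/10$, which give the stronger bound $V<1/4$.

Next we bound $z$. We have
$$\partial_\alpha\big[\Lambda(\alpha,K)-f(\alpha K)\big]=k(k-1)\alpha^{k-2}(1-\alpha K)(1-K^{k-1})\ge0.$$
So (3) and (4) imply $f(aK)>f(a)K$ when $\alpha\ge a$. When $\alpha<a$, the same inequality follows because $f$ is increasing. It rearranges to
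$$1+\gamma z>(1-z)^{-(k-2)},\qquad\text{where }\gamma=\frac{(k-1)a}{k-(k-1)a}.$$
Bernoulli's inequality gives $a\le1-\frac1{k(k-1)}$, so $\gamma\le k-2+\frac1{k+1}$. Also $(1-z)^{-(k-2)}\ge1+(k-2)z+\binom{k-1}2z^2$. Therefore
$$z<\frac2{(k^2-1)(k-2)}.$$

Now we verify (5).

- For $k=3$, both $V$ and $z$ are below $1/4$. By (1), $D\ge Ke^{-V}$, so $3D^2\ge\frac{27}{16}e^{-1/2}>1$.
- For $k\ge4$, we have $(k-2)(V+z)\le\frac14+\frac2{15}<0.4$, so $(k-1)(V+z)<0.6$. Since $D\ge1-V-z$, it follows that $kD^{k-1}\ge0.4k$.

This proves (5). In particular, $V\le3$ for every $k\ge2$.

**Step 2: $P<\beta z/2$.** Suppose instead that $P\ge\beta z/2$, and replace $P$ by $\beta z/2$ in the first bound of (4). The resulting expression increases in $D$ on $[0,1-\beta z/2]$, and $D\le\alpha K\le1-\beta z/2$. Hence
$$N(1)\le L(\alpha,K):=f(\alpha K)-\tfrac k2(\alpha K)^{k-1}(1-\alpha)(1-K).$$
We have
$$\partial_\alpha L=k(k-1)\alpha^{k-2}K^{k-1}\big(1-\alpha K-\tfrac{\beta z}2\big)+\tfrac k2(\alpha K)^{k-1}z\ge0.$$
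To contradict (3), it therefore suffices to prove $L(\alpha,K)\le\Lambda(\alpha,K)$ for $\alpha\in[a,1]$.

As a function of $K$, $L$ has the form $AK^{k-1}-A'K^k$ with $A>0$. So $L-\Lambda$ is first convex and then concave on $[0,1]$, where either part may be empty. It is nonpositive at $K=0$ and zero at $K=1$.

Convexity of $j\mapsto\alpha^j$ gives $\omega(\alpha)\le k(1+\alpha^{k-1})/2$. So the slope of $L-\Lambda$ at $K=1$ is
$$k(k-\tfrac12)\beta\alpha^{k-1}-(k-1)\beta\,\omega(\alpha)\ge\tfrac{k\beta}2\big(k\alpha^{k-1}-(k-1)\big)\ge0.$$
Thus $L-\Lambda\le0$ on the concave part, by the tangent at 1. On the convex part it is nonpositive because it is so at both endpoints.

**Step 3: one bidder dominates.** Suppose $u_i\le V/2$ for all $i$. Then $P\ge\beta z/2$ at every vertex of the cube: at the origin $z=0$, and at the other vertices $P\ge\beta/2$ by (2). So the inequality holds on the whole cube, contradicting Step 2.

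We may therefore assume $u_1>V/2$. Write
$$u=u_1,\qquad w=V-u,\qquad r=r_1=u+z_1,\qquad q=1-F_1=\frac r{1+u}.$$
We claim that
$$uq\ge V\beta.\tag{6}$$

Let $\kappa=\prod_{j\ne1}K_j$. Then $P\ge q\,(1-\kappa/(1+w))$. By Step 2,
$$q\Big(1-\frac\kappa{1+w}\Big)-\frac\beta2(1-K_1\kappa)<0.$$
The left side is affine in $\kappa$. It is nonnegative at $\kappa=0$, since $q\ge u/(1+u)\ge\beta/2$. So it is negative at $\kappa=1$, which says that $\beta z_1>2qw/(1+w)$.

Substituting $z_1=q(1+u)-u$ and $\beta(1+u)=V-\beta w$ gives
$$qC>u\beta,\qquad\text{where }C=V-\beta w-\frac{2w}{1+w}.$$
In particular $C>0$, and (6) follows if $u^2\ge VC$. Now
$$u^2-VC=w\Big(w+V\beta-\frac{2Vw}{1+w}\Big).$$
This is nonnegative, because $V\le3$ gives
$$\frac{2Vw}{1+w}\le V\sqrt w\le w+\frac{V^2}4\le w+V\beta.$$

**Step 4: competition among the copies of bidder 1.** Let $\bar q_j(x)=r_j/(r_j+xK_j)$ for $1\le x<p_j$. Set $\bar q_j(x)=0$ if $x\ge p_j$ or $z_j=0$. Put $G(x)=\prod_{j\ne1}(1-\bar q_j(x))$.

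At least two values exceed $x$ if two copies of bidder 1 do, or if exactly one does along with a copy of another bidder. So Lemma 5 gives $T(1)\ge I_1+I_2$, where
$$I_1=\int_1^{p_1}\big(1-f(1-\bar q_1)\big)\,dx,\qquad I_2=\int_1^{p_1}k\bar q_1(1-\bar q_1)^{k-1}(1-G^k)\,dx.$$

In $I_1$ substitute $y=1-\bar q_1(x)$. This variable runs from $F_1$ to $K_1$, and $dx=(r/K_1)(1-y)^{-2}dy$. We obtain
$$I_1=\frac r{K_1}\big(\omega(K_1)-\omega(F_1)\big)=uq\,\sigma(K_1,F_1).$$
For $k=2$ we have $\sigma\equiv1$, so (6) completes the proof in that case.

**Step 5: the case $k\ge3$.** Put
$$b=\frac u{1+u},\qquad s=\sigma(1,\alpha),\qquad m=\sum_{i+j\le k-2}(i+j)=\frac{k(k-1)(k-2)}3.$$
Since $F_1\ge K_1\alpha$ and $K_1^{i+j}\ge1-(i+j)z_1$, we have $\sigma(K_1,F_1)\ge s-mz_1$.

Define $\varepsilon$ by $b(u+\varepsilon)=V\beta$. Since $uq=br=b(u+z_1)$, inequality (6) says that $z_1\ge\varepsilon$. Also $\varepsilon\le(V^2-u^2)/u\le3w$, because $V<2u$.

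We have $r\le V+z$ and $\alpha^{k-2}\ge1-(k-2)V$. So (5) gives
$$s\ge\binom k2\alpha^{k-2}\ge\frac{k(k-1)}4\ge mr.$$
Consequently
$$I_1-\Gamma\ge b\big[(z_1-\varepsilon)(s-mr)-mr\varepsilon\big]\ge-k(k-1)(k-2)\,brw.\tag{7}$$

It remains to show that $I_2$ covers this loss. On $[1,p_1)$ we have $\bar q_1(x)\ge q/x$ and $1-\bar q_1(x)\ge F_1$. The inequality $1-y\ge\sqrt y\ln(1/y)$ on $(0,1]$ gives
$$1-G(x)^k\ge kG(x)^{k/2}\ln\frac1{G(x)}\ge kG(1)^{k-1}\sum_{j\ne1}\bar q_j(x).$$

The function $\bar q_j(x)/x$ is the derivative of $-\ln\big(1+(r_j-xz_j)^+/x\big)$, and $(r_j-p_1z_j)^+\le u_j$. Hence, for $j\ne1$,
$$\int_1^{p_1}\frac{\bar q_j(x)}x\,dx\ge\ln\frac{1+u_j}{1+u_j/p_1}\ge\frac{u_j}{1+u_j}\Big(1-\frac1{p_1}\Big)\ge\frac{u_j}{1+w}\cdot\frac ur.$$
Using $F_1G(1)=D$ and $qu/r=b$, we get
$$I_2\ge k^2D^{k-1}\frac{bw}{1+w}\ge k(k-1)(k-2)\,brw.\tag{8}$$
The last step uses (5) and $r(1+w)\le r+w\le V+z$. Adding (7) and (8) gives $T(1)\ge\Gamma$. This proves Lemma 7, and with it Theorem 1. ∎

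**Remark.** Theorem 1 fails against the ex ante relaxation used in [1, 5], already for three bidders. Take $R_1(q)=1-q$ and $R_2(q)=R_3(q)=\min(q,1-q)$. The ex ante revenue is 2, whereas $\mathrm{SPA}_2<1+\int_1^\infty(1+x)^{-2}dx=3/2$.

## 4. Matroids: proof of Theorem 2

Discard loops. An element of a set $S$ is a *coloop* of $S$ if deleting it lowers the rank. Let $\operatorname{col}(S)$ be the number of coloops of $S$.

In any matroid, let $S_t$ be the set of bidders with value above $t$. By the greedy algorithm, the optimal welfare is $\int_0^\infty\operatorname{rk}(S_t)\,dt$. A bidder's VCG utility is her marginal contribution to welfare. This equals the measure of the set of $t$ for which she is a coloop of $S_t$. Therefore
$$\text{VCG revenue}=\int_0^\infty\big(\operatorname{rk}(S_t)-\operatorname{col}(S_t)\big)\,dt.\tag{9}$$
The integrand does not decrease when an element is added, so this revenue is monotone in the values.

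### The guarantee

Let $\bar X_i$ be the largest value among the $k$ copies of bidder $i$, and now let $S_t=\{i:\bar X_i>t\}$. Put
$$\theta_i=\inf\{t\ge0:i\notin\operatorname{span}(S_t\setminus\{i\})\}.$$
This threshold is independent of all copies of $i$. Up to endpoints, $i$ is a coloop of $S_t$ exactly when $\theta_i<t<\bar X_i$.

Let $A$ be the expected VCG revenue in the original matroid at the values $\bar X_i$. There, bidder $i$ wins and pays $\theta_i$ whenever $\bar X_i>\theta_i$. So
$$A\ge\sum_i\mathbb E\big[\theta_i\mathbf 1\{\bar X_i>\theta_i\}\big].\tag{10}$$

In the replicated matroid, a copy of $i$ is a coloop at level $t$ exactly when $i$ is a coloop of $S_t$ and that copy is the only one above $t$. Applying (9) to both matroids gives
$$\mathrm{VCG}_k=A+\sum_i\mathbb E\,T_i(\theta_i),\tag{11}$$
where $T_i(\theta)=\int_\theta^\infty\Pr[\text{at least two copies of }i\text{ exceed }t]\,dt$.

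Next we bound OPT in the style of Ronen's lookahead argument [10]. Let $I$ be a feasible set of largest virtual value for the first copies. The set $\{i\in I:\varphi_i>t\}$ is an independent subset of $S_t$. At most $\operatorname{rk}(S_t)-\operatorname{col}(S_t)$ of its members are not coloops of $S_t$. Each of its other members satisfies $\theta_i\le t<\varphi_i$. Integrating over $t$ gives
$$\mathrm{OPT}\le A+\sum_i\mathbb E\,u_i(\theta_i).\tag{12}$$

By (10)–(12), the bound $k\,\mathrm{OPT}\le(k+1)\mathrm{VCG}_k$ follows if, for every fixed $\theta\ge0$,
$$\theta\Pr[\bar X_i>\theta]+(k+1)T_i(\theta)-k\,u_i(\theta)\ge0.\tag{13}$$

By continuity at zero we may take $\theta>0$. Scale so that $\theta+u_i(\theta)=1$, and put $y=\max(\theta,a)$. Lemma 5 gives $\Pr[\bar X_i>\theta]\ge1-\theta^k$. Proposition 6, applied to bidder $i$ alone, gives $T_i(\theta)\ge h(y)-\theta$. So the left side of (13) is at least
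$$(k+1)h(y)-k-\theta^{k+1}\ge(k+1)h(y)-k-y^{k+1}.$$
The last expression vanishes at $y=1$. Its derivative is $(k+1)\big(ky^{k-1}-y^k-(k-1)\big)$, which is nonpositive on $[0,1]$. This proves (13).

### Tightness

There are $m$ identical units. Take $m$ bidders of constant value 1, and $m^2$ bidders with $\Pr[X>x]=\delta/(x+\delta)$, where $\delta=1/(km)$.

Offer a very high price to the latter bidders, and sell the remaining units at price 1. This shows $\mathrm{OPT}\ge m+m^2\delta=m(1+1/k)$.

Now apply (9) to the replicated market. The integrand is always at most $m$. For $t>1$, the number of values above $t$ is binomial with mean at most $m/t$. By the Chernoff bound, it reaches $m$ with probability at most $(e^{1-1/t}/t)^m$.

If it does not reach $m$, the integrand equals the number of bidders with at least two copies above $t$. That number has expectation at most $m^2\binom k2\delta^2/t^2\le1/t^2$. Hence, by dominated convergence,
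$$\mathrm{VCG}_k\le m+1+m\int_1^\infty\Big(\frac{e^{1-1/t}}t\Big)^mdt=m+o(m).$$
So the constant $k/(k+1)$ cannot be improved. ∎

## 5. An anonymous reserve: proofs of Theorems 3 and 4

We return to one item and the original bidders. The next lemma shows that revenue beyond what one bidder can provide forces competition. The idea of setting aside one unit of revenue comes from [1].

**Lemma 8.** Suppose $\sup R_i\le1$ for every $i$, and $\mathrm{OPT}>1$. Then for all $t>0$,
$$\text{(a)}\quad D(t)\le\frac{t^2K(t)}{(1+t)(J(t)-1)},\qquad\qquad\text{(b)}\quad\int_t^\infty\Big(1+\frac1x\Big)P(x)\,dx\ge\ln\frac{J(t)-1}t.$$

*Proof.* We have $u_i\le r_i\le1$ and $J\ge\mathrm{OPT}>1$. Put
$$\Pi=\prod_j(1-u_j),\qquad\Pi_i=\prod_{j\ne i}(1-u_j),\qquad\eta=V-1+\Pi.$$
If $\nu$ is a sum of independent Bernoulli variables with means $u_i$, then $\eta=\mathbb E(\nu-1)^+$. It follows that
$$\max(0,V-1)\le\eta\le\sum_{i<j}u_iu_j,\qquad\eta\le V-u_i\ \text{ for every }i.$$
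In particular,
$$t^2\prod_i(1+u_i/t)\ge t^2+Vt+\eta\ge(1+t)(t+V-1).\tag{14}$$
Together with (1) and $J\le t+V$, this proves (a).

For (b), we claim that
$$(1+t)P\ge1-\frac{t\,(K+\sum_iz_i\Pi_i)}{t+\eta}.\tag{15}$$
For fixed $t$ and $u_1,\dots,u_n$, both sides are affine in each $z_i$. So it suffices to check the vertices.

- **At least two $z_i$ equal 1.** Then $P=1$, and (15) is clear.
- **Only $z_i$ equals 1.** Put $W=V-u_i$. By (2), $(1+t)P\ge1-t(1-W)/(t+W)$. This suffices if $W\ge1$. Otherwise use $\Pi_i\ge1-W$ and $\eta\le W$.
- **All $z_i$ equal 0.** The right side of (15) is $\eta/(t+\eta)$. By (14) and $V\le1+\eta$,
$$P=1-\frac{1+V/t}{\prod_i(1+u_i/t)}\ge\frac\eta{t^2+Vt+\eta}\ge\frac\eta{(1+t)(t+\eta)}.$$

Now let $\Theta=J-1+\Pi$. Then $0<\Theta\le t+\eta$, and $\Theta'=K+\sum_iz_i\Pi_i\ge0$ almost everywhere. So (15) gives
$$\Big(1+\frac1t\Big)P\ge\frac1t-\frac{\Theta'}\Theta=-\frac d{dt}\ln\frac\Theta t.$$
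Integrate, using $\Theta(t)=t$ for large $t$ and $\Theta\ge J-1$. ∎

### Proof of Theorem 3

Normalize $\mathrm{AR}=1$. A reserve $p$ earns at least $p\Pr[X_i\ge p]$, so $\sup R_i\le1$ for every $i$. We may assume $\mathrm{OPT}>1$.

Let $Z$ be the second-highest value. The reserve $t$ earns $t\Pr[\max_iX_i\ge t]+\mathbb E(Z-t)^+$. By Lemma 5,
$$t(1-D(t))+\int_t^\infty P(x)\,dx\le1.\tag{16}$$

**Reduction to a linear program.** Define
$$\ell(t)=\max\Big(0,\ln\frac{J(t)-1}t\Big),\qquad g(t)=-t\,\ell'(t).$$
Since $J(t)-t$ is nonincreasing, $\ell$ is positive exactly on an interval $(0,t_1)$. On that interval $g=1-tK/(J-1)\in[0,1]$, and beyond it $g=0$.

By Lemma 8(b), the function
$$\Psi(t)=\int_t^\infty\Big[\Big(1+\frac1x\Big)P(x)-\frac{g(x)}x\Big]dx$$
is nonnegative. Integration by parts gives
$$\int_t^\infty\Big[P(x)-\frac{g(x)}{1+x}\Big]dx=\frac t{1+t}\Psi(t)+\int_t^\infty\frac{\Psi(x)}{(1+x)^2}\,dx\ge0.$$

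For $t<t_1$, Lemma 8(a) reads $D\le\frac t{1+t}(1-g)$. Substituting both bounds into (16) yields
$$\frac{t^2g(t)}{1+t}+\int_t^\infty\frac{g(x)}{1+x}\,dx\le\frac1{1+t}.$$
For $t>t_1$ this holds trivially.

Put $y(s)=\int_{1/s}^\infty\frac{g(x)}{1+x}\,dx$, with $y(0)=0$. Then, almost everywhere,
$$y'\ge0,\qquad y'(s)+y(s)\le\frac s{1+s},\qquad\ell(1/s)=\int_0^s(1+x)\,y'(x)\,dx.$$

**A dual solution.** Let $s_1=1.6$, $s_0=s_1-\ln(2+s_1)$, and $\mu(s)=(e^{s-s_0}-1)^+$. For $0\le s\le s_1$,
$$\mu(s)+\int_s^{s_1}\mu(x)\,dx=1+\max(s,s_0)\ge1+s.$$
Multiply by $y'(s)$ and integrate. By Fubini's theorem,
$$\ell(1/s_1)\le\int_0^{s_1}\mu\,(y'+y)\,ds\le\int_{s_0}^{s_1}\frac{s\,\mu(s)}{1+s}\,ds=\lambda-\int_\lambda^{2.6}\frac{e^{x-\lambda}-1}x\,dx,$$
where $\lambda=1+s_0=2.6-\ln3.6=1.319066\ldots$

The last integral equals
$$e^{-\lambda}\sum_{j\ge1}\frac{2.6^j-\lambda^j}{j\cdot j!}-(1-e^{-\lambda})\ln\frac{2.6}\lambda.$$
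All terms of the series are positive, and the first ten sum to more than $4.1220$. Also $e^{-\lambda}>0.26738$ and $\ln(2.6/\lambda)<0.67860$. So the integral exceeds $0.6049$, and $\ell(1/s_1)<0.7142$. Finally,
$$\mathrm{OPT}\le J(1/s_1)\le1+\frac{e^{\ell(1/s_1)}}{s_1}<1+\frac{e^{0.7142}}{1.6}<2.277.\qquad∎$$

### Proof of Theorem 4

Normalize the revenue of the auction with the one duplicate to 1. By the one-bidder case of the Bulow–Klemperer theorem [2], the two copies alone yield at least their monopoly revenue. So $\sup R_i\le1$ for every $i$. The second-highest original value $Z$ satisfies $\mathbb EZ\le1$. Both facts survive truncation, and we may assume $\mathrm{OPT}>1$.

Apply Lemma 8(b), then Lemma 5, and then $\ln x\le x/e$ with $x=Ze^{-t}/t$. This gives
$$\ln\frac{\mathrm{OPT}-1}t\le\mathbb E\Big[\Big(Z-t+\ln\frac Zt\Big)\mathbf 1\{Z>t\}\Big]\le1+\frac{e^{-1-t}}t.$$
At $t=0.35$ the right side is below $1.741$. Hence $\mathrm{OPT}\le1+0.35\,e^{1.741}<3$. ∎
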